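\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Des}{\mathrm{Des}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title{Learning Mixtures of Many Mallows Models\\ with Unknown Noise Levels in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a mixture of Mallows models, each voter reports a noisy copy of one of $k$ rankings of $n$ items. When the noise levels are unknown and unequal, the algorithm of Liu and Moitra learns the mixture in time $n^{k^{O(k)}}$. We show that time polynomial in both $n$ and $k$ suffices whenever the scaling parameters are bounded away from one. Our algorithm returns a mixture of Mallows models that is close in total variation distance. It needs no separation between the components, no lower bound on their weights and no relation between $n$ and $k$. It even allows the voters who share a center to have an arbitrary, unknown distribution of noise levels.

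When $n$ is at least $k$ times a polylogarithmic factor, we also recover the centers exactly, along with the weights and scaling parameters, in polynomial time. We prove that some condition of this kind is necessary. The main new tool is a family of tests for $N$ nearby candidate centers, under which no component can lend support to many more than $\sqrt N$ of them.
\end{abstract}

\section{Introduction}

\subsection{Background}

A standard way to model a collection of rankings is to view them as noisy copies of a consensus. The Mallows model $M(\phi,\pi)$ \cite{Mallows} has a center $\pi$, which is a ranking of $n$ items, and a scaling parameter $\phi\in[0,1]$. It outputs the ranking $\sigma$ with probability
$$\Pr_{M(\phi,\pi)}[\sigma]=\frac{\phi^{d(\sigma,\pi)}}{Z_n(\phi)}$$
where $d$ is the Kendall-Tau distance. A population with several schools of thought calls for a mixture of these models, and there is no reason for the schools to be equally noisy.

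Braverman and Mossel \cite{BM} gave an algorithm for one component and Awasthi et al.\ \cite{ABSV} gave one for two. Chierichetti et al.\ \cite{CDKL} handled well-separated centers. Liu and Moitra \cite{LM} solved the problem for every constant number $k$ of components, with unknown scaling parameters, assuming $n\ge 10k^2$. The degree of their polynomial is $k^{O(k)}$. When the scaling parameters are separated from each other and from one, they reduce the running time to $2^{O(k^2)}\poly(n)$. Mao and Wu \cite{MW} brought the sample complexity down to $O(\log n)$ for constant $k$ and a single known scaling parameter.

Liu and Moitra asked how far the dependence on $k$ can be improved, and they identified two obstacles. Telling apart components with the same center can take exponentially many samples. And algorithms that only ask about the positions of specified items incur a cost of about $n^{\log k}$ on certain instances whose scaling parameter tends to one. This leaves a basic question. If the scaling parameters are unknown but stay away from one, can a mixture with many components be learned efficiently?

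\subsection{Our Results and Techniques}

We show that it can, and in a more general model. Fix a constant $\gamma\in(0,1/2]$. A \emph{mixture with $k$ centers} is a distribution
\begin{equation}\label{eq:model}
M=\sum_{i=1}^k w_i\int M(\phi,\pi_i)\,d\nu_i(\phi)
\end{equation}
where the $\pi_i$ are distinct and each $\nu_i$ is an arbitrary probability measure on $[0,1-\gamma]$. Thus every voter may have a personal noise level. A mixture of $k$ Mallows models with scaling parameters at most $1-\gamma$ takes this form after we group its components by center. Throughout, the degrees of our polynomials depend on $\gamma$ and on nothing else.

\begin{theorem}\label{thm:density}
There is an algorithm that, given $k$, $\epsilon$, $\delta$ and samples from any mixture $M$ with at most $k$ centers, has running time and sample complexity
$$\poly\Big(n,k,\frac1\epsilon,\log\frac1\delta\Big)$$
and outputs a mixture $\widehat M$ of polynomially many Mallows models. With probability at least $1-\delta$, we have $d_{TV}(M,\widehat M)\le\epsilon$.
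\end{theorem}

We can also learn the parameters. Up to logarithmic factors we need as many items as centers, in place of the $10k^2$ items required in \cite{LM}.

\begin{theorem}\label{thm:param}
There is a constant $C=C(\gamma)$ for which the following holds. Let $\alpha,\theta\in(0,1)$, let $M$ be a mixture with $k$ centers whose weights are all at least $\alpha$, and suppose $n\ge Ck\log^2\frac{n}{\alpha\theta}$. There is an algorithm with running time and sample complexity
$$\poly\Big(n,\frac1\alpha,\frac1\theta,\log\frac1\delta\Big)$$
that with probability at least $1-\delta$ outputs exactly the set $\{\pi_1,\dots,\pi_k\}$. It also estimates each $w_i$, and each moment $\int\phi^\ell d\nu_i$ with $\ell\le\log\frac n{\alpha\theta}$, to within $\theta$.
\end{theorem}

In particular, for a mixture of $k$ Mallows models with distinct centers we learn every parameter. So in this regime the exponential lower bound of \cite{LM} concerns only the task of resolving several scaling parameters on one center.

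Theorem~\ref{thm:param} needs a lower bound on $n$, although Theorem~\ref{thm:density} does not. The reason is that one noisy component can be imitated by many quiet ones:

\begin{theorem}\label{thm:lower}
Let $n\ge3$, $t\ge2$ and $k=n^t$. Recovering the centers of a mixture of at most $k$ Mallows models with probability $2/3$ requires $\Omega(k^{t-1})$ samples. This holds even if the centers are distinct, the weights are at least $\frac1{4k}$ and the scaling parameters are at most $\frac12$.
\end{theorem}

Both algorithms begin by finding a short list that contains every center of noticeable weight. We grow the candidates one item at a time, so the task is to discard a wrong candidate whenever the list becomes long. The hard case is that of many candidates lying close together. The data may contain any number of light components that are not on the list. We do not attempt to learn these components, and we control them with two ideas.

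The first is a \emph{square root lemma} (Lemma~\ref{lem:sqrt}). Given $N$ candidates within distance $R$ of one another, it produces a test for each. Any component that is about as noisy as the one we seek, or noisier, contributes a nonnegative amount to every test. Its contributions add up to at most $2^R\sqrt N$, wherever its center is. Hence some candidate scores so low that it can be discarded. The second idea handles the quieter components, whose contributions can be negative. Two samples from such a component are unusually close to each other. We can therefore filter these samples out by comparing them with fresh ones, without knowing where they came from.

The number of components enters only through this filter. For instance, when all components have the same known scaling parameter, we find a list of $\poly(1/\alpha)$ rankings that contains every center of weight $\alpha$, even if there are $n!$ components (Theorem~\ref{thm:list}).

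To go from the list to the parameters, we construct a test function that isolates one center. Using a factorization due to Zagier \cite{Zagier}, we write it as a power series in the unknown $\phi$. We then supply the powers of $\phi$ from the sample itself. Reversing $j$ correctly ordered adjacent pairs multiplies the probability of a ranking by $\phi^j$, whatever $\phi$ is.

Our results are for fixed $\gamma$, whereas \cite{LM} allows $\gamma=1/\poly(n)$ for fixed $k$. The centers cannot be recovered in time polynomial in both $k$ and $1/\gamma$, because the sample complexity has order $\gamma^{-2\lfloor\log_2k\rfloor-2}$ as $\gamma\to0$ \cite{MW}. We do not know whether density estimation is possible with a degree independent of $\gamma$.

\subsection*{Further Related Work}

De, O'Donnell and Servedio \cite{DOS} gave $n^{O(\log k)}$ time algorithms for several other noise models on permutations, with a common known noise level. The analogous problem on the hypercube is noisy population recovery \cite{DRWY,WY}. For a known noise rate, Lovett and Zhang \cite{LZ} obtained a $k^{O(\log\log k)}$ dependence on $k$, and De, Saks and Tang \cite{DST} a polynomial one. For unknown noise, Lovett and Zhang \cite{LZ2} gave a quasi-polynomial time algorithm.

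We borrow from this line of work. Extending and pruning prefixes goes back to \cite{DRWY}. Section~\ref{sec:ident} adapts to permutations the nearest-neighbor filter and the conjugation by the noise operator from \cite{LZ,DST}, and the damped inclusion-exclusion from \cite{DST}. Signed tests on pairs of adjacent items come from \cite{LM}. Recognizing the least noisy component from distances between samples is familiar from Gaussian mixtures \cite{AK}.

\section{Preliminaries}

\subsection{Basic Notation}

We write $\sigma(a)$ for the position of item $a$ in the ranking $\sigma$, and $\sigma|_B$ for the order that $\sigma$ induces on a set $B$. The distance $d(\sigma,\pi)$ is the number of pairs that $\sigma$ and $\pi$ order differently. We let $\id=(1,\dots,n)$ and $d(\pi)=d(\pi,\id)$. Note that $\sum_a|\pi(a)-a|\le 2d(\pi)$. We take $0^0=1$, so that $M(0,\pi)$ is a point mass. The \emph{flip rate} of $M(\phi,\pi)$ is
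$$p(\phi)=\frac{\phi}{1+\phi}$$
If $\phi\le1-\gamma$ then $1-2p(\phi)\ge\gamma/2$. We set $\lambda=\sqrt{1-\gamma}$. All constants, including those in $O(\cdot)$ and $\Omega(\cdot)$, may depend on $\gamma$. Arithmetic operations have unit cost.

We use two standard descriptions of $\sigma\sim M(\phi,\pi)$. In the first, $\sigma$ is built from the top. The remaining items are indexed $0,1,\dots$ in the order of $\pi$, and item $i$ comes next with probability proportional to $\phi^i$. The second is repeated insertion \cite{DPR}. Let $U_a$ count the items that precede $a$ in $\pi$ and follow it in $\sigma$. Then the $U_a$ are independent, and $\Pr[U_a=i]$ is proportional to $\phi^i$ for $0\le i<\pi(a)$.

The $U_a$ determine $\sigma$ and add up to $d(\sigma,\pi)$. There are at most $2^{b+s}$ vectors of $b$ nonnegative integers with sum at most $s$. Hence at most $2^{b+s}$ rankings of $b$ items lie within distance $s$ of a given one.

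\subsection{Prefixes, Blocks and Descents}

\begin{definition}
A \emph{prefix} of length $t$ is a sequence of $t$ distinct items. Let $u$ and $r$ be prefixes on the same items. Cut the positions after every $j$ for which $u$ and $r$ have the same set of first $j$ items. The resulting intervals are the \emph{blocks} of $u$ relative to $r$. A block is nontrivial if it has more than one position.
\end{definition}

Within a block, the pairs on which $u$ and $r$ disagree form a connected graph. So a block of size $b$ contributes at least $b-1$ to $d(u,r)$.

\begin{definition}
$\Des(\pi)$ is the set of $a\in[n-1]$ such that $\pi$ ranks $a+1$ before $a$.
\end{definition}

We have $|\Des(\pi)|\le d(\pi)$, and $\Des(\pi)$ is empty only for $\pi=\id$.

\section{Basic Facts}

This section gathers what we need to know about a single sample $\sigma\sim M(\phi,\pi)$.

\subsection{What Does a Sample Look Like Locally?}

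\begin{fact}\label{fact:blocks}
Divide the positions into intervals and condition on the set of items in each. Then the orders within the intervals are independent, and an interval with item set $B$ is distributed as $M(\phi,\pi|_B)$. Moreover, suppose $\phi\le1-\gamma$ and fix $s$ values of $t$. With probability at least $c_0^s$, where $c_0=\prod_{j\ge1}(1-(1-\gamma)^j)$, the rankings $\sigma$ and $\pi$ have the same set of first $t$ items for all of these values.
\end{fact}
\begin{proof}
After conditioning, pairs in different intervals contribute a fixed amount to $d(\sigma,\pi)$. This gives the first statement. Since $Z_n=\prod_{j\le n}\frac{1-\phi^j}{1-\phi}$, the probability for one value of $t$ is $Z_tZ_{n-t}/Z_n\ge\prod_{j\le t}(1-\phi^j)\ge c_0$. By the first statement we can impose the $s$ conditions one after another.
\end{proof}

\begin{fact}\label{fact:pairs}
Consider any collection of disjoint pairs of items. Conditioned on the order of all the other pairs, $\sigma$ orders a given pair differently from $\pi$ with probability at most $p(\phi)$. Equality holds if the pair is consecutive in $\pi$.
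\end{fact}
\begin{proof}
Exchanging the two items of a wrongly ordered pair leaves the order of the other pairs unchanged. It lowers $d(\sigma,\pi)$ by at least one, and by exactly one if the items are consecutive in $\pi$.
\end{proof}

\begin{fact}\label{fact:disp}
There is a constant $C_0$ such that for $\phi\le1-\gamma$, every set $B$ of items and every $s\ge0$,
$$\Pr\Big[\sum_{a\in B}|\sigma(a)-\pi(a)|>C_0(|B|+s)\Big]\le e^{-s}$$
\end{fact}
\begin{proof}
We have $\sigma(a)-\pi(a)=V_a-U_a$, where $V_a$ counts the items that follow $a$ in $\pi$ and precede it in $\sigma$. The $U_a$ are independent with geometric tails, and by reversal so are the $V_a$. Cauchy-Schwarz gives $\E\exp(c\sum_{a\in B}(U_a+V_a))\le e^{|B|}$ for a small constant $c$. Now apply Markov's inequality.
\end{proof}

\subsection{Separating Two Centers}

A sample is unlikely to be closer to a distant ranking than to its own center. The proof is in Appendix~\ref{app}.

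\begin{lemma}\label{lem:sep}
There is a constant $c_1>0$ such that for all $\phi\le1-\gamma$, all rankings $\pi,\tau$ and all $s\ge0$,
$$\Pr_{M(\phi,\pi)}[d(\sigma,\tau)-d(\sigma,\pi)\le s]\le\lambda^{-s}e^{-c_1d(\pi,\tau)}$$
\end{lemma}

\subsection{Inverting Zagier's Matrix}

Let $A_b(z)$ be the matrix with entries $z^{d(\sigma,\sigma')}$, indexed by the rankings of $b$ items. Liu and Moitra used Zagier's formula for its determinant. We use the factorization from which that formula is derived.

\begin{theorem}[\cite{Zagier}; see also {\cite[Propositions 1.8.3 and 1.8.4]{MS}}]\label{thm:zagier}
There are permutation matrices $P_{i,j}$ and $P'_{i,j}$, not depending on $z$, such that for $|z|<1$
$$A_b(z)=\prod_{j=2}^b\Big[(I-z^{j}P_{j-1,j})\cdots(I-z^2P_{1,j})\Big]\Big[(I-z^{j-1}P'_{j-1,j})\cdots(I-zP'_{1,j})\Big]^{-1}$$
\end{theorem}

Let $\|\cdot\|$ denote the largest $\ell_1$-norm of a column. For $|z|\le\lambda$, each of the $b-1$ terms of the product, and its inverse, has norm at most $\prod_{i\ge1}\frac{1+\lambda^i}{1-\lambda^i}$. Therefore
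\begin{equation}\label{eq:zagier}
\|A_b(z)\|,\ \|A_b(z)^{-1}\|\le e^{O(b)}\qquad\text{for all complex }|z|\le\lambda
\end{equation}

\section{Identifiability}\label{sec:ident}

In this section we assume that we have a list containing all the centers, and we show how to read off the parameters. The list itself is constructed in Section~\ref{sec:alg}, independently of what we do here.

\begin{theorem}\label{thm:ident}
Let $M$ be a mixture with $k$ centers and let $L\ge1$ be an integer. Suppose we are given a list $\cL$ of at most $e^L$ rankings that contains every center, and that $n\ge CkL^2$ for a sufficiently large constant $C$. Then for any $\tau\in\cL$ and any integer $0\le\ell\le L$, we can estimate
$$\sum_{i}w_i\,\one[\pi_i=\tau]\int\phi^\ell\,d\nu_i(\phi)$$
to within $e^{-L}$, with probability $1-\delta$, in time $\poly(n,e^L,\log\frac1\delta)$.
\end{theorem}

Relabel the items so that $\tau=\id$, and set $\zeta=e^{-L}/4$. We will choose integers
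$$L\ll R\le D\ll R_1\ll S\ll H\ll R_2$$
in this order. Here $x\ll y$ means that $y$ is a sufficiently large constant multiple of $x$. We will have $D=O(R)$, so all of them are $O(L)$.

\subsection{Isolating a Center}

We start with a function of the component $(\phi,\pi)$ that approximates $\one[\pi=\id]$. It is built from the following polynomial, whose construction is in Appendix~\ref{app}.

\begin{claim}\label{claim:poly}
For every $R\ge1$ there is an explicit polynomial $q$ of degree $D=O(R)$ such that $q(0)=1$, $q(1)=\dots=q(R)=0$ and $|q(x)|\le e^{c_1x/2}$ for all integers $x\ge0$.
\end{claim}

Write $q(x)=\sum_{j\le D}q_j\binom xj$. The $q_j$ are finite differences of $q$ at zero, so $|q_j|\le e^{O(D)}$. Let $\cJ$ consist of all sets of size at most $D$ that are contained in $\Des(\pi)$ for some $\pi\in\cL$ with $d(\pi)\le R_1$. Then $|\cJ|\le e^L2^{R_1}$.

For $J\in\cJ$, let $\spn(J,\sigma)$ be the union over $a\in J$ of the intervals of positions with endpoints $\sigma(a)$ and $\sigma(a+1)$. Let $G$ be the set of $\sigma$ such that $d(\sigma,\id)<d(\sigma,\pi)$ for every $\pi\in\cL$ with $d(\pi)>R$. Finally define
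$$g(\phi,\pi)=\sum_{J\in\cJ}q_{|J|}\,\one[J\subseteq\Des(\pi)]\Pr_{M(\phi,\pi)}\big[\sigma\in G,\ |\spn(J,\sigma)|\le S\big]$$

\begin{lemma}\label{lem:g}
For all $\pi\in\cL$ and $\phi\le1-\gamma$, we have $|g(\phi,\pi)-\one[\pi=\id]|\le\zeta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sep}, $\Pr[\sigma\in G]$ is at least $1-e^{L-c_1R}$ when $\pi=\id$. It is at most $e^{-c_1d(\pi)}$ when $d(\pi)>R$.

First suppose $d(\pi)>R_1$. For $0<\kappa\le1$ we have $\sum_{j\le D}\binom xj\le\kappa^{-D}e^{\kappa x}$. Taking $\kappa=\min(1,c_1/2)$ gives $|g(\phi,\pi)|\le e^{O(D)-c_1R_1/2}\le\zeta$.

Now suppose $d(\pi)\le R_1$. Then every subset of $\Des(\pi)$ of size at most $D$ is in $\cJ$. Without the condition on the span, $g(\phi,\pi)$ would therefore equal $q(|\Des(\pi)|)\Pr[\sigma\in G]$. This is within $e^{L-c_1R}$ of one if $\pi=\id$. It is zero if $1\le|\Des(\pi)|\le R$, and otherwise its absolute value is at most $e^{-c_1R/2}$. In each case it is within $\zeta/2$ of $\one[\pi=\id]$.

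It remains to restore the condition on the span. With $B=\{a,a+1:a\in J\}$ we have
$$|\spn(J,\sigma)|\le 2|J|+2\sum_{b\in B}|\sigma(b)-b|\le2D+4R_1+2\sum_{b\in B}|\sigma(b)-\pi(b)|$$
By Fact~\ref{fact:disp} this exceeds $S$ with probability $e^{-\Omega(S)}$. So the condition changes $g$ by at most $2^{R_1}e^{O(D)}e^{-\Omega(S)}\le\zeta/2$.
\end{proof}

\subsection{Expanding in the Scaling Parameter}

The function $g$ refers to $\Des(\pi)$, which we cannot observe. We now trade this dependence on $\pi$ for a dependence on $\phi$.

\begin{lemma}\label{lem:series}
There are functions $h_0,h_1,\dots$ on rankings with the following properties:
\begin{enumerate}
\item[(1)] $g(\phi,\pi)=\sum_{j\ge0}\phi^j\,\E_{M(\phi,\pi)}[h_j]$ for all $\pi$ and all $\phi\le1-\gamma$.
\item[(2)] $|h_j|\le e^{O(S)}\lambda^{-j}$, and $h_j(\sigma')=0$ unless $\sigma'$ is within distance $j$ of $G$.
\item[(3)] $h_j$ can be evaluated in time $\poly(n)e^{O(S+j)}$.
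\end{enumerate}
\end{lemma}
\begin{proof}
Fix $J\in\cJ$ and $\sigma$ with $|\spn(J,\sigma)|\le S$. Split the span into maximal runs of consecutive positions. Let $\mathcal O$ be the set of rankings obtained from $\sigma$ by permuting the items within each run. The matrix $A(z)=(z^{d(\sigma_1,\sigma_2)})_{\sigma_1,\sigma_2\in\mathcal O}$ is a tensor product of matrices $A_b(z)$, one for each run. Let $\Psi$ be the diagonal matrix with entries $\one[J\subseteq\Des(\sigma_1)]$ for $\sigma_1\in\mathcal O$, and set
$$T(z)=A(z)\Psi A(z)^{-1}=\sum_{j\ge0}z^jT_j$$
By \eqref{eq:zagier} and Cauchy's estimate, $\|T_j\|\le e^{O(S)}\lambda^{-j}$. Also $T_j(\sigma_1,\sigma_2)=0$ when $d(\sigma_1,\sigma_2)>j$. Indeed, the coefficients of $A(z)$ and $\Psi$ have this property, products of power series preserve it, and $A^{-1}=\sum_i(I-A)^i$ as a formal series.

Given $\pi$, let $\bar\pi\in\mathcal O$ be the ranking in which each run is sorted according to $\pi$. For $\sigma'\in\mathcal O$ we have $d(\sigma',\pi)=d(\sigma',\bar\pi)+d(\bar\pi,\pi)$. So the restriction of $M(\phi,\pi)$ to $\mathcal O$ is a multiple of column $\bar\pi$ of $A(\phi)$. For each $a\in J$ the items $a$ and $a+1$ lie in the same run, so $J\subseteq\Des(\bar\pi)$ if and only if $J\subseteq\Des(\pi)$. Since $TA=A\Psi$, it follows that
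\begin{equation}\label{eq:conj}
\one[J\subseteq\Des(\pi)]\Pr_{M(\phi,\pi)}[\sigma]=\sum_{j\ge0}\phi^j\sum_{\sigma'\in\mathcal O}T_j(\sigma,\sigma')\Pr_{M(\phi,\pi)}[\sigma']
\end{equation}
Write $T_j^J(\sigma,\sigma')$ for these entries, extended by zero to $\sigma'\notin\mathcal O$, and define
$$h_j(\sigma')=\sum_{J\in\cJ}q_{|J|}\sum_{\sigma\in G,\ |\spn(J,\sigma)|\le S}T^J_j(\sigma,\sigma')$$
Summing \eqref{eq:conj} gives (1), and the claim about the support of $h_j$ is immediate.

Now fix $J$ and $\sigma'$. If $\sigma$ contributes to the inner sum, then every run of its span contains $\sigma'(a)$ for some $a\in J$. The span is specified by how far the runs extend to the left and right of these positions, so there are at most $2^{2D+S}$ possibilities for it. Together with $\sigma'$, each possibility determines $\mathcal O$, and it contributes at most $\|T_j\|$ to the inner sum. This proves (2). Column $\sigma'$ of $T(z)$, up to order $z^j$, involves only the at most $2^{S+j}$ members of $\mathcal O$ within distance $j$ of $\sigma'$. We can compute it by power series arithmetic on this set, which proves (3).
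\end{proof}

\subsection{Multiplying by an Unknown Scaling Parameter}

Let $I$ be an interval of $R_2$ consecutive items. We call $I$ \emph{clean} if every center $\pi_i$ with $d(\pi_i)\le R_2$ ranks the items of $I$ in increasing order. This condition refers to the $k$ true centers and not to the whole list.

\begin{lemma}\label{lem:clean}
Given $I$ and $\ell\le L$, we can construct a function $h$ with $|h|\le e^{O(H)}$ that can be evaluated in time $\poly(n)e^{O(H)}$. If $I$ is clean, then for every center $\pi_i$ and every $\phi\le1-\gamma$,
$$\big|\E_{M(\phi,\pi_i)}[h]-\phi^\ell\,\one[\pi_i=\id]\big|\le2\zeta$$
\end{lemma}
\begin{proof}
A \emph{slot} of $\sigma$ is a pair of positions $(2x-1,2x)$ that both hold items of $I$. Say $\sigma$ is \emph{good} if it has at least $4H$ slots and at least $H$ of the first $4H$ are in increasing order. For good $\sigma$ and $j\le H$, let $\Phi_j\sigma$ be the result of reversing the first $j$ increasing slots. This operation does not change the set of slots, so $\Phi_j$ is at most $2^{4H}$-to-one and its preimages are easy to list. Define
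$$h(\sigma'')=\sum_{j=0}^{H-\ell}\ \sum_{\sigma'\text{ good},\ \Phi_{j+\ell}\sigma'=\sigma''}h_j(\sigma')$$
The bounds on $|h|$ and on the running time follow from Lemma~\ref{lem:series}. Now let $\pi=\pi_i$. There are two cases.

First suppose $d(\pi)\le R_2$, so that $\pi$ is increasing on $I$. By Fact~\ref{fact:disp}, with probability $1-e^{-R_2}$ we have $\sum_{a\in I}|\sigma(a)-a|=O(R_2)$. If $s$ items of $I$ have positions outside $I$, this sum is at least $s^2/4$. Hence $s=O(\sqrt{R_2})$ and there are at least $R_2/2-1-s\ge4H$ slots. By Fact~\ref{fact:blocks}, given the contents of all the pairs $(2x-1,2x)$, the slots are increasing independently, each with probability at least $1/2$. So $\sigma$ is good with probability $1-e^{-\Omega(H)}$.

For good $\sigma'$ we have $\Pr[\Phi_j\sigma']=\phi^j\Pr[\sigma']$. Therefore
$$\E_{M(\phi,\pi)}[h]=\phi^\ell\sum_{j=0}^{H-\ell}\phi^j\,\E_{M(\phi,\pi)}\big[h_j\cdot\one[\text{good}]\big]$$
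Since $\phi^j|h_j|\le e^{O(S)}\lambda^j$, this differs from $\phi^\ell g(\phi,\pi)$ by at most $e^{O(S)}(\lambda^{H-\ell}+e^{-\Omega(H)})\le\zeta$. Lemma~\ref{lem:g} finishes this case.

Second suppose $d(\pi)>R_2$. If $h(\sigma'')\neq0$, then $\sigma''$ is within distance $2H$ of $G$. Since $\pi\in\cL$, this forces $d(\sigma'',\id)-d(\sigma'',\pi)\le4H$. Lemma~\ref{lem:sep} now gives $|\E_{M(\phi,\pi)}[h]|\le e^{O(H)-c_1R_2}\le\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ident}]
We may assume $n\ge4kR_2^2$, so there are $4kR_2$ disjoint intervals of $R_2$ items. A center with $d(\pi_i)\le R_2$ spoils at most $R_2$ of them, so at least three quarters are clean. For each interval, estimate $\E_M[h]$ to within $\zeta$ from $e^{O(L)}\log(n/\delta)$ samples. By Lemma~\ref{lem:clean}, every clean interval gives the desired quantity to within $3\zeta$. We output the median of the estimates.
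\end{proof}

\section{The General Algorithm}\label{sec:alg}

We now construct the list. We work with an arbitrary mixture $M$: a component $(\phi,\pi)$ is drawn from some distribution, with $\phi\in[0,1]$, and we observe $\sigma\sim M(\phi,\pi)$. Fix $\alpha\in(0,1]$ and a target flip rate $p^*$ with $0\le p^*\le p(1-\gamma)$.

\begin{definition}
A component is \emph{on target} if $\phi\le1-\gamma$ and $p^*\le p(\phi)\le p^*+\frac1n$. A ranking is \emph{heavy} if the on-target components with that center have total weight at least $\alpha$. A prefix is heavy if some heavy ranking begins with it.
\end{definition}

\begin{theorem}\label{thm:list}
Let $k\ge1$, and suppose that the components with flip rate less than $p^*$ have at most $k$ distinct centers. Given $p^*$, $\alpha$ and $k$, there is an algorithm that runs in time $\poly(n,k,\frac1\alpha,\log\frac1\delta)$ and outputs a list of $\poly(k/\alpha)$ rankings. With probability at least $1-\delta$, the list contains every heavy ranking.
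\end{theorem}

The parameters in this section are chosen afresh. Let $K=\lceil8/(c_0\alpha)\rceil$. Choose an integer $R=O(\log(2k/\alpha))$ with $e^R\ge k/\alpha$ and $Ke^{-c_1R}\le1/2$. Let $\Lambda$ be a sufficiently large constant integer multiple of $R$, and set
$$N=\lceil e^{5\Lambda}\rceil,\qquad N^*=2^{7R}KN$$
Our goal is the following pruning step. Given more than $N^*$ distinct prefixes of length $t$, which we call \emph{candidates}, find one that is not heavy.

Lemma~\ref{lem:sqrt} constructs the tests we will use. Claim~\ref{claim:spread} handles candidates that are spread out. Claim~\ref{claim:encode} encodes a cluster of candidates as a set system. Lemma~\ref{lem:filter} removes the components that are too quiet, and Lemma~\ref{lem:score} then finds a candidate to delete.

\subsection{The Square Root Lemma}

Think of $z\in\{0,1\}^E$ as an unknown set that we want to compare with each member $J$ of a family. Checking that $z$ contains a small set $J$ is cheap in the presence of noise. Checking that $z$ contains nothing else involves every coordinate and is far too expensive. Instead we impose a small penalty for each additional element. The variance of the resulting estimator is governed by the sum of the squares of the penalties.

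\begin{lemma}\label{lem:sqrt}
Let $\cJ$ be a family of $N$ distinct subsets of a finite set $E$, each of size at most $R$. In polynomial time we can compute numbers $a_{J,e}\in[0,\frac12]$ such that the polynomials
$$s_J(z)=\prod_{e\in J}z_e\prod_{e\in E\setminus J}(1-a_{J,e}z_e)$$
have the following properties:
\begin{enumerate}
\item[(1)] $\sum_{J\in\cJ}s_J(z)\le2^R\sqrt N$ for every $z\in[0,1]^E$.
\item[(2)] $\sum_ea_{J,e}^2\le R$ for at least half of the $J\in\cJ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order $E$ arbitrarily. Among the members of $\cJ$ that agree with $J$ on all elements before $e$, let $b_{J,e}$ be the fraction that contain $e$. Set $a_{J,e}=\frac12\sqrt{b_{J,e}}$. For uniformly random $J$ we have $\E[b_{J,e}]=\Pr[e\in J]$. So $\E\sum_ea_{J,e}^2\le R/4$, and (2) follows from Markov's inequality.

By the chain rule, $\frac1N=\prod_{e\in J}b_{J,e}\prod_{e\notin J}(1-b_{J,e})$. Hence $\prod_{e\in J}a_{J,e}\ge2^{-R}N^{-1/2}$. Now build a random set by scanning $E$ in order. If the choices so far agree with some $J\in\cJ$, include the next element $e$ with probability $a_{J,e}z_e$, and otherwise omit it. This is well defined because $a_{J,e}$ depends only on the part of $J$ before $e$. The process outputs $J\in\cJ$ with probability $s_J(z)\prod_{e\in J}a_{J,e}$. These probabilities add up to at most one, which gives (1).
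\end{proof}

\subsection{Reducing to a Single Cluster}

Two prefixes are \emph{near} if they have the same items and are at distance at most $R$. Greedily choose a maximal set of candidates of which no two are near.

\begin{claim}\label{claim:spread}
If this set has at least $K$ members, then with probability $1-\delta$ we can find a candidate that is not heavy, in time $\poly(n,K,\log\frac1\delta)$.
\end{claim}
\begin{proof}
Keep $K$ of the members. Assign a sample to the member $u$ if its prefix of length $t$ has the same items as $u$ and is strictly closer to $u$ than to every other kept member on those items. These events are disjoint, so one of them has probability at most $c_0\alpha/8$. If $u$ is heavy, Fact~\ref{fact:blocks} and Lemma~\ref{lem:sep} show that its event has probability at least $\alpha c_0(1-Ke^{-c_1R})\ge c_0\alpha/2$. We estimate all $K$ probabilities to within $c_0\alpha/8$ and return the member with the smallest estimate.
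\end{proof}

Otherwise, some prefix $r$ is near more than $2^{7R}N$ candidates. We call these candidates the \emph{cluster}, and we relabel the items so that $r=(1,\dots,t)$. A ranking \emph{reverses} a pair of items if it puts the larger one first. Let $m=\lfloor t/3\rfloor$. The cluster has at most $2^{t+R}$ members, so $t\ge\log_2N\ge7\Lambda$. Hence $m\ge\Lambda$ and $t\le4m$.

Let $u$ be in the cluster. Each nontrivial block of $u$ relative to $r$ contains a reversed pair that is consecutive in $u$. Pick one from each such block and call the resulting set of pairs $J(u)$. It consists of at most $R$ disjoint pairs.

\begin{claim}\label{claim:encode}
We can efficiently find $m$ disjoint pairs of the form $\{a,a+1\}\subseteq[t]$, called \emph{probes}, and a family $\cJ$ of $N$ distinct sets of the form $J(u)$, such that no member of $\cJ$ contains a probe.
\end{claim}
\begin{proof}
Given $J(u)$, the nontrivial blocks are specified by how far each extends to the left and right of the smaller item of its pair. These are at most $2R$ numbers with sum at most $R$. The blocks contain at most $2R$ items in total, so there are then at most $2^{3R}$ choices for $u$. Thus $u\mapsto J(u)$ is at most $2^{6R}$-to-one, and there are more than $2^RN$ distinct sets $J(u)$.

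For each $j\le m$, choose the $j$th probe uniformly from $\{3j-2,3j-1\}$ and $\{3j-1,3j\}$. A set $J(u)$ contains at most one of these two pairs, so it avoids all the probes with probability at least $2^{-R}$. The method of conditional expectations finds a choice that is avoided by $N$ of the sets.
\end{proof}

\subsection{Filtering Out Components with Smaller Scaling Parameters}

Let $X(\sigma)\in\{0,1\}^m$ record which probes $\sigma$ reverses. Set
$$\Delta=6\sqrt{m\Lambda},\qquad p_0=\max\Big(0,\ p^*-\frac{3\Delta}{\gamma m}\Big),\qquad f(p)=2p(1-p)$$
We call a component \emph{quiet} if its flip rate is less than $p_0$. We call a ranking $\sigma$ \emph{plausible} if $\|X(\sigma)\|_1\ge mp^*-\Delta$.

To filter a sample $\sigma$, we draw $W=\lceil e^{3\Lambda}\rceil$ fresh samples from $M$, called witnesses. We accept $\sigma$ if it is plausible and
$$\|X(\sigma)-X(\sigma')\|_1\ge mf(p^*)-2\Delta\qquad\text{for every plausible witness }\sigma'$$
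Let $F(\sigma)$ be the probability of acceptance over the choice of witnesses. It depends only on $X(\sigma)$.

\begin{lemma}\label{lem:filter}
The filter has the following properties:
\begin{enumerate}
\item[(1)] Suppose an on-target component has a center whose prefix of length $t$ is near $r$. A sample from it is rejected with probability at most $e^{-\Lambda}$.
\item[(2)] The probability that a sample from $M$ comes from a quiet component and is accepted is at most $e^{-\Lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), all but at most $2R$ probes avoid the nontrivial blocks of the prefix. These probes are consecutive and increasing in the center. By Fact~\ref{fact:pairs} they are reversed independently with probability $p(\phi)$. So for any fixed $x\in\{0,1\}^m$, their expected contribution to $\|X(\sigma)-x\|_1$ is at least
$$mp^*+(1-2p^*)\|x\|_1-2R-1$$
Note that $2R+1\le\Delta/2$. For $x=0$ the expression is at least $mp^*-\Delta/2$. If $x=X(\sigma')$ for a plausible $\sigma'$, it is at least $mf(p^*)-3\Delta/2$. By Hoeffding's inequality, each of the at most $W+1$ conditions fails with probability at most $e^{-\Delta^2/(2m)}=e^{-18\Lambda}$. A union bound proves (1).

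For (2), we may assume $p_0>0$. Since $f'\ge\gamma$ on $[0,p^*]$, we have $mf(p_0)\le mf(p^*)-3\Delta$. Say that a sample has \emph{type} $\pi$ if it is plausible and comes from a quiet component with center $\pi$. There are at most $k\le e^\Lambda$ types, and an accepted sample from a quiet component has one of them. If a type has probability $v$, the probability that $\sigma$ has this type and no witness does is $v(1-v)^W\le1/W$. Summing over the types gives at most $e^{-2\Lambda}$.

In the remaining case, some witness $\sigma'$ comes from a quiet component with the same center as $\sigma$, and yet $\|X(\sigma)-X(\sigma')\|_1\ge mf(p_0)+\Delta$. Consider independent samples from any two quiet components with the same center, and reveal the probes in order. By Fact~\ref{fact:pairs}, the two samples disagree with the center on the next probe independently, with conditional probabilities $x,y\le p_0\le\frac12$. So they disagree with each other with conditional probability $x(1-y)+y(1-x)\le f(p_0)$. The number of disagreements is therefore dominated by a binomial random variable, and it reaches $mf(p_0)+\Delta$ with probability at most $e^{-72\Lambda}$. The total is at most $e^{-2\Lambda}+We^{-72\Lambda}\le e^{-\Lambda}$.
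\end{proof}

\subsection{Finding a Candidate to Delete}

Let $E$ be the union of the sets in $\cJ$, so that $E$ is a set of pairs that contains no probe. Apply Lemma~\ref{lem:sqrt}, and let $\cJ'$ consist of the sets that satisfy its second property.

Along with each sample $\sigma$, we draw an independent random matching of the positions $1,\dots,t$. Take fair bits $y_0,\dots,y_{t-1}$ and match $j$ with $j+1$ when $y_{j-1}=0$ and $y_j=1$. Any $s$ disjoint pairs of adjacent positions are all matched with probability $4^{-s}$. A pair $e\in E$ is \emph{active} if its items occupy two positions matched to each other. Define
$$\widehat z_e=\one[e\text{ is active}]\cdot\frac{\one[\sigma\text{ reverses }e]-p_0}{1-2p_0},\qquad Y_J=s_J(\widehat z)$$
and define the \emph{score} of $J\in\cJ'$ to be
$$\mathrm{score}(J)=\E_{M}\Big[F(\sigma)\,Y_J\,\one\big[|Y_J|\le e^{\Lambda/2}\big]\Big]$$

\begin{lemma}\label{lem:score}
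Some $J\in\cJ'$ has score at most $\frac12e^{-\Lambda/4}$. If $u$ is a heavy member of the cluster and $J(u)\in\cJ'$, then $J(u)$ has score at least $e^{-\Lambda/4}$.
\end{lemma}
\begin{proof}
In this proof the hidden constants do not depend on the ratio $\Lambda/R$. Condition on the component $(\phi,\pi)$, on the matching, and on everything about $\sigma$ except the order within each active pair. This determines $F(\sigma)$, because exchanging two adjacent items affects no other pair and no probe is in $E$. By Fact~\ref{fact:blocks}, the $\widehat z_e$ are now independent. Let $z_e$ be their conditional means. Writing $p=p(\phi)$, an active pair has
$$z_e=\frac{1-p-p_0}{1-2p_0}\ \text{ if $\pi$ reverses $e$},\qquad z_e=\frac{p-p_0}{1-2p_0}\ \text{ otherwise}$$
and an inactive pair has $z_e=0$.

Suppose the component is not quiet, so that $p_0\le p\le\frac12$. Then $z\in[0,1]^E$, and $z_e\ge\frac12$ for active pairs that $\pi$ reverses. Since $s_J$ is multilinear, the conditional mean of $Y_J$ is $s_J(z)$. Since $|\widehat z_e|\le2/\gamma$ and $z_e\ge0$, its conditional second moment is at most
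$$(2/\gamma)^{2R}\prod_{e\notin J}\big(1+4a_{J,e}^2/\gamma^2\big)=e^{O(R)}$$
So the truncation changes the conditional mean by at most $e^{O(R)-\Lambda/2}$. By Lemma~\ref{lem:filter}, the quiet components contribute at most $e^{-\Lambda/2}$ to the score in absolute value. For $\Lambda/R$ large, we conclude that
\begin{equation}\label{eq:score}
\Big|\mathrm{score}(J)-\E\big[F(\sigma)\,s_J(z)\,\one[\text{not quiet}]\big]\Big|\le\tfrac14e^{-\Lambda/4}
\end{equation}
The integrand in \eqref{eq:score} is nonnegative. By Lemma~\ref{lem:sqrt}, its average over $J\in\cJ'$ is at most $2^{R+1}/\sqrt N\le\frac14e^{-\Lambda/4}$. This proves the first statement.

For the second statement, let $J=J(u)$ and consider an on-target component whose center begins with $u$. The pairs of $J$ are consecutive in the center. Apply Fact~\ref{fact:blocks} just before and just after each of them, and then account for the matching. This shows that all of them are active with probability at least $(c_0^2/4)^R$.

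On this event we bound $s_J(z)$ from below. The center reverses at most $R$ pairs of $E$, including those of $J$, and each contributes a factor of at least $\frac12$. Every other active pair has
$$z_e\le\frac2\gamma\Big(\frac{3\Delta}{\gamma m}+\frac1n\Big)=O\big(\sqrt{\Lambda/t}\big)$$
There are at most $t$ active pairs. By Cauchy-Schwarz, the sum of $a_{J,e}z_e$ over these other pairs is $O(\sqrt{R\Lambda})$. Since $1-x\ge e^{-2x}$ on $[0,\frac12]$, we get $s_J(z)\ge2^{-R}e^{-O(\sqrt{R\Lambda})}$.

Using Lemma~\ref{lem:filter} and $\alpha\ge e^{-R}$, the expectation in \eqref{eq:score} is therefore at least
$$\alpha\big((c_0^2/4)^R-e^{-\Lambda}\big)\,2^{-R}e^{-O(\sqrt{R\Lambda})}\ge2e^{-\Lambda/4}$$
once $\Lambda/R$ is a sufficiently large constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Start from the empty prefix. For $t=1,\dots,n$, extend each current prefix by one item in all possible ways. Then delete candidates until at most $N^*$ remain.

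To delete a candidate, we use Claim~\ref{claim:spread} if it applies. Otherwise we form $\cJ'$ and estimate every score to within $\frac18e^{-\Lambda/4}$. Each score is the mean of a random variable bounded by $e^{\Lambda/2}$ that we can generate from $W+1$ samples, so this takes polynomial time. We take the set $J$ with the smallest estimate and delete a member $u$ of the cluster with $J(u)=J$. By Lemma~\ref{lem:score}, $u$ is not heavy.

There are at most $n^2N^*$ deletions, and $N^*=\poly(k/\alpha)$. We use fresh samples for each deletion and give it failure probability $\delta/(n^2N^*)$. Then with probability $1-\delta$ no heavy prefix is ever deleted.
\end{proof}

\subsection{Finding the Mixture}

Now let $M$ be as in \eqref{eq:model}, with $n\ge2$. At most $n$ multiples of $1/n$ lie in $[0,p(1-\gamma)]$. A center of weight at least $\alpha$ is heavy, with threshold $\alpha/n$, for one of these choices of $p^*$. We apply Theorem~\ref{thm:list} to each choice and take the union. This gives, in polynomial time, a list of $\poly(nk/\alpha)$ rankings that contains every center of weight at least $\alpha$. Both of our main theorems follow.

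\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $\beta=c(\epsilon/(nk))^3$ for a small constant $c$. Compute a nonempty list that contains every center of weight at least $\beta/k$. Two Mallows models with the same center, whose scaling parameters differ by at most $\beta^2/(10n^3)$, are within total variation distance $\beta$ \cite[Lemma 2]{LM}. Let $Q_1,\dots,Q_T$ be the Mallows models whose center is on the list and whose scaling parameter is a multiple of $\beta^2/(10n^3)$ in $(0,1-\gamma]$. Then $T=\poly(nk/\beta)$.

Let $\mathcal V$ be the set of probability vectors $v$ of length $T$ with all entries at least $\beta/T$, and write $Q_v=\sum_jv_jQ_j$. Some $v^*\in\mathcal V$ satisfies $d_{TV}(M,Q_{v^*})\le3\beta$. To see this, move the mass of the light centers to $Q_1$, round the scaling parameters, and mix in a $\beta$ fraction of the uniform vector.

For $v\in\mathcal V$, consider the loss
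$$\psi_v(\sigma)=\log\frac{\sum_jQ_j(\sigma)}{Q_v(\sigma)}$$
It is convex in $v$, takes values in $[0,\log(T/\beta)]$, and has partial derivatives bounded by $T/\beta$. Projected stochastic gradient descent \cite{NJLS} therefore finds $\widehat v\in\mathcal V$ with $\E_M[\psi_{\widehat v}-\psi_{v^*}]\le\beta$, with probability $1-\delta/2$, in time $\poly(n,T,\frac1\beta,\log\frac1\delta)$. Replacing $M$ by $Q_{v^*}$ gives
$$\mathrm{KL}(Q_{v^*}\,\|\,Q_{\widehat v})=\E_{Q_{v^*}}[\psi_{\widehat v}-\psi_{v^*}]\le\beta+6\beta\log(T/\beta)\le\epsilon^2/2$$
By Pinsker's inequality, $d_{TV}(M,Q_{\widehat v})\le3\beta+\epsilon/2\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
Since $k\le1/\alpha$, we can compute a list $\cL$ of size $\poly(n/\alpha)$ that contains every center. Apply Theorem~\ref{thm:ident} to every $\tau\in\cL$ and every $\ell\le L$, where
$$L=\Big\lceil\log|\cL|+\log\frac n{\alpha\theta}\Big\rceil=O\Big(\log\frac n{\alpha\theta}\Big)$$
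We may assume $n\ge4$, so every estimate has error at most $\alpha\theta/4$. The centers are exactly those $\tau$ whose estimate for $\ell=0$ exceeds $\alpha/2$, and that estimate gives the weight. Dividing the estimate for $\ell$ by the estimate for $0$ gives $\int\phi^\ell d\nu_i$ to within $\theta$.
\end{proof}

\section{Lower Bounds}

Finally we show that when $n=k^{o(1)}$, polynomially many samples do not determine the centers. We replace one slightly noisy component by many noiseless ones.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
At most $n^j$ rankings are within distance $j$ of $\id$, since each is reached in $j$ steps that either do nothing or exchange two adjacent items. Let $P=M(1/k,\id)$, and let $P'$ be $P$ conditioned on $d(\sigma)\le t$. Since $n/k\le\frac12$, we have $Z_n(1/k)\le2$ and
$$d_{TV}(P,P')\le\sum_{j>t}(n/k)^j\le2n^{1-t^2}$$
Let $U$ be the uniform distribution on $\{\sigma:2\le d(\sigma)\le t\}$. Consider $M=\frac12P+\frac12U$ and $M'=\frac12P'+\frac12U$. We regard $U$ and $M'$ as mixtures of the point masses $M(0,\sigma)$.

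Each of $M$ and $M'$ has at most $n^t=k$ components, with distinct centers. A center in the support of $U$ has weight at least $\frac1{2k}$. In both mixtures $\id$ has weight at least $\frac14$. The rankings at distance one from $\id$ are centers of $M'$, with weight at least $\frac1{4k}$, but they are not centers of $M$. So an algorithm that recovers the centers can tell $M$ from $M'$. Since $d_{TV}(M,M')\le n^{1-t^2}\le k^{1-t}$, it needs $\Omega(k^{t-1})$ samples.
\end{proof}

\appendix

\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
By Markov's inequality, it is enough to show that
$$\E_{M(\phi,\pi)}\big[\lambda^{d(\sigma,\tau)-d(\sigma,\pi)}\big]\le e^{-c_1d(\pi,\tau)}$$
We use induction on $n$, and we may assume $\tau\ne\pi$. Index the items $0,\dots,n-1$ in the order of $\pi$. Let $x(i)$ be the index of item $i$ in $\tau$, and let $\delta_i$ be the number of pairs containing $i$ on which $\pi$ and $\tau$ disagree.

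Item $i$ comes first in $\sigma$ with probability proportional to $\phi^i$. It then contributes $x(i)-i$ to the exponent, and deleting it lowers $d(\pi,\tau)$ by $\delta_i$. Put $\mu=\phi/\lambda$, so that $\mu\le\lambda$. The inductive step reduces to
\begin{equation}\label{eq:step}
\sum_i\mu^i\lambda^{x(i)}e^{c_1\delta_i}\le\sum_i\phi^i
\end{equation}
Let $i_0$ be the least index with $x(i_0)\ne i_0$, and let $i_1>i_0$ satisfy $x(i_1)=i_0$. Exchanging the values $x(i_0)$ and $x(i_1)$ increases $\sum_i\mu^i\lambda^{x(i)}$ by
$$(\mu^{i_0}-\mu^{i_1})(\lambda^{i_0}-\lambda^{x(i_0)})\ge\phi^{i_0}(1-\lambda)^2$$
By the rearrangement inequality, the resulting sum is still at most $\sum_i\phi^i$. Hence
$$\sum_i\mu^i\lambda^{x(i)}\le\sum_i\phi^i-\phi^{i_0}(1-\lambda)^2$$
For $i<i_0$ we have $\delta_i=0$. For $i\ge i_0$, put $u_i=(i-i_0)+(x(i)-i_0)$. Then $u_i\ge i-i_0$, $\delta_i\le u_i$ and $\mu^i\lambda^{x(i)}\le\phi^{i_0}\lambda^{u_i}$. Therefore
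$$\sum_i\mu^i\lambda^{x(i)}(e^{c_1\delta_i}-1)\le\phi^{i_0}\sum_{v\ge0}\ \sup_{u\ge v}\lambda^u(e^{c_1u}-1)$$
The last sum depends only on $\lambda$ and $c_1$, and by dominated convergence it tends to zero with $c_1$. Choosing $c_1$ so that it is at most $(1-\lambda)^2$ proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:poly}]
Let $\kappa\le\min(1,c_1/4)$ be the reciprocal of an integer, and let $B$ be a large constant multiple of $1/\kappa$. Let $\mathsf T$ be the Chebyshev polynomial of degree $\kappa BR$, and set
$$q(x)=\prod_{j=1}^R\Big(1-\frac xj\Big)\cdot\frac{\mathsf T\big(1+\frac{R-x}{BR}\big)}{\mathsf T\big(1+\frac1B\big)}$$
Then $q$ has degree $O(R)$, equals one at zero and vanishes at $1,\dots,R$.

Let $x>R$ be an integer. The product has absolute value $\binom{x-1}R\le\kappa^{-R}e^{\kappa x}$. The argument of $\mathsf T$ in the numerator either lies in $[-1,1]$ or has absolute value at most $x/(BR)$. We have $|\mathsf T(y)|\le1$ for $|y|\le1$, and $|\mathsf T(y)|\le(2|y|)^{\kappa BR}\le e^{\kappa BR|y|}$ for $|y|\ge1$. So the numerator is at most $e^{\kappa x}$ in absolute value. The denominator is at least $\frac12(1+B^{-1/2})^{\kappa BR}$, which exceeds $\kappa^{-R}$ when $B$ is large. Thus $|q(x)|\le e^{2\kappa x}\le e^{c_1x/2}$.
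\end{proof}

\end{document}
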